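\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\BP}{\mathrm{BP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gar}[1]{\mathbb{G}_{a(#1)}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Xg}{\mathfrak{X}}
\newcommand{\Yg}{\mathfrak{Y}}
\newcommand{\Zg}{\mathfrak{Z}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Gg}{\mathfrak{G}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Dh}{\mathcal{D}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\gen}[1]{\langle #1\rangle}

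\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Perfect complexes on the stack of formal groups]{Thick subcategories of perfect complexes on the stack of formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, at every prime, the thick tensor ideals of perfect complexes on the stack of $p$-local formal groups, that is, of compact objects in the stable category of $\BP_*\BP$-comodules. At infinite height this proves J. Palmieri's thick subcategory conjecture for the mod $2$ Steenrod algebra, and its analogue for the reduced powers at odd primes.
\end{abstract}

\maketitle

\section{Introduction}

The stack $\Xg$ of $p$-local formal groups is stratified by height, and the theorem of M. Hopkins and J. Smith \cite{HS} says that height is the only invariant of a thick subcategory of finite $p$-local spectra. For perfect complexes on $\Xg$ itself this is false. The cohomology of $\Xg$ is the $E_2$-term of the Adams--Novikov spectral sequence, which contains non-nilpotent classes of positive filtration, such as $\alpha_1$ for $p=2$ and $\beta_1$ for odd $p$. The cone of such a class is non-zero at every height and yet does not generate the category.

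Perfect complexes on $\Xg$ are the compact objects of M. Hovey's stable category of even $\BP_*\BP$-comodules \cite{Hov}. After $p$-completion, that category is the category of cellular modules over the cofibre of $\tau$ in $\mathbb{C}$-motivic homotopy theory \cite{GWX}. T. Barthel and D. Heard proved a version of the nilpotence theorem for it \cite{BH}, and families of exotic periodicities were found by M. Andrews, B. Gheorghe and A. Krause \cite{And}, \cite{Ghe}, \cite{Kra}. As far as we know, the classification of its thick tensor ideals has remained open at every prime. The recent work on finite flat groupoids \cite{Lau} and on dualizable $K(n)$-local spectra \cite{OAI}, \cite{Ma} concerns other categories.

We give this classification. A non-zero perfect complex $M$ has three invariants. The first is the least height $h(M)$ at which it is non-zero. A formal group of height $(p-1)k$ has an automorphism of order $p$, and $q(M)$ is the least $k$ for which the fibre of $M$ is not perfect over the group it generates. Finally, the fibre at the additive formal group determines a closed subset $V(M)$ of an explicit affine scheme $V$. Theorem \ref{main} shows that these invariants determine the thick ideal generated by $M$, and says exactly which triples occur.

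The third invariant involves a second open problem. Sheaves at infinite height are comodules over the dual of the algebra of reduced powers, which for $p=2$ is the Steenrod algebra. For $p=2$, J. Palmieri proved a nilpotence theorem and conjectured that the thick subcategories of finite modules are classified by the invariant ideals of an explicit ring \cite{Pal99}. The odd primary nilpotence theorem is left open in \cite{Pal01}. The case of finite sub-Hopf algebras is treated in \cite{HP}. Theorem \ref{steenrod} proves Palmieri's conjecture and its analogue for the reduced powers at odd primes. We do not treat the Bockstein at odd primes, which plays no role on $\Xg$.

Our point of view is that of N. Naumann \cite{Nau}: comodules depend only on the stack, so one may change the presentation at will, and the strata are presented by any Landweber exact algebra of the right height. This reduces the problem to the automorphism groups of formal groups over fields. It also lets us leave the Hopf algebroid when gluing the strata. For that we use families of formal modules, and vector bundles defined by the functions on the formal group.

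Section \ref{prelim} collects the results we quote. Section \ref{strata} reduces to the strata and treats finite height. Section \ref{infinite} deals with infinite height. In section \ref{glue} we determine how the pieces are attached and prove the main theorem.

\section{Preliminaries on tensor ideals and supports}\label{prelim}

Our tensor categories are homotopy categories of rigid, idempotent complete, symmetric monoidal stable $\infty$-categories. We write $\gen{M}$ for the thick tensor ideal generated by $M$. A morphism $f$ is \emph{nilpotent} if $f^{\otimes a}=0$ for some $a$. A tensor functor \emph{detects nilpotence} if every morphism it kills is nilpotent. The following is standard, see \cite{Bal}.

\begin{lemma}\label{tt}
i) For a morphism $f$, the objects $M$ with $f^{\otimes a}\otimes M=0$ for some $a$ form a thick ideal.\\
ii) Let $\varphi$ be the fibre of the coevaluation $\one\to M'\otimes M'^{\vee}$, viewed as a map to $\one$. Then $M\in\gen{M'}$ if and only if $\varphi^{\otimes a}\otimes M=0$ for some $a$.\\
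iii) If $\Phi$ detects nilpotence and $\Phi M\in\gen{\Phi M'}$, then $M\in\gen{M'}$.
\end{lemma}

\begin{proof}
Part i) is \cite{Bal}, Proposition 2.12. As $\varphi\otimes M'=0$, it gives one implication in ii). Conversely, $\cone(\varphi^{\otimes a})$ lies in $\gen{M'}$, and $M$ is a retract of $\cone(\varphi^{\otimes a})\otimes M$ if $\varphi^{\otimes a}\otimes M=0$. In iii), part ii) shows that a tensor power of $M$ lies in $\gen{M'}$, and $M$ is a retract of $M\otimes M^\vee\otimes M$.
\end{proof}

For an affine group scheme $\Gamma$ over a field, $\Dh(\Gamma)$ is the bounded derived category of its finite dimensional representations. Let $\Gar{r}=\Spec\F_p[T]/(T^{p^r})$, and let $u$ be the element of its group algebra dual to $T^{p^{r-1}}$ in the monomial basis. Let $V_r(\Gamma)$ be the scheme of homomorphisms $\Gar{r}\to\Gamma$.

\begin{theorem}\label{quoted}
Let $\Gamma$ be an infinitesimal group scheme over $\F_p$ of height at most $r$.\\
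i) (\cite{SFB2}, Theorem 5.2, Corollary 6.8, Theorem 7.2) There is a natural map $\psi:H^{\mathrm{ev}}(\Gamma,\F_p)\to\F_p[V_r(\Gamma)]$ inducing a homeomorphism of spectra. The support of $\Ext^*_\Gamma(M,M)$ becomes a closed cone $V(M)\subseteq V_r(\Gamma)$. A point $\nu\neq0$ over a field $K$ lies in $V(M)$ if and only if $\nu^*M_K$ is not perfect over $K[u]/(u^p)$. One has $V(M\otimes M')=V(M)\cap V(M')$.\\
ii) (\cite{FP}, \cite{BIKP}; cf. \cite{Bal}, Proposition 8.5) In $\Dh(\Gamma)$ one has $M\in\gen{M'}$ if and only if $V(M)\subseteq V(M')$.\\
iii) (\cite{FS}; \cite{SFB1}, Proposition 1.2, Theorem 5.2) The points of $V_r(\GL_d)$ are the maps $\prod_{i<r}\exp(T^{p^i}\alpha_i)$, for commuting matrices $\alpha_i$ with $\alpha_i^p=0$. For $0\le i<r$ there is a class in $H^{2p^i}(\GL_d,\gl_d^{(r)})$ whose matrix entries, restricted to the $r$-th Frobenius kernel, are sent by $\psi$ to the $p^r$-th powers of the entries of $\alpha_i$.\\
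iv) (\cite{Jan}, II.10.2) There is a non-zero representation $\St_r$ of $\GL_d$ on a finite free $\Z$-module whose reduction modulo $p$ is projective over the $r$-th Frobenius kernel.
\end{theorem}

The classes in iii) are defined on all of $\GL_d$, which is essential below. For a vector bundle $\Eh$ of rank $d$, we write $\St_r(\Eh)$ for the bundle associated with $\St_r$, and similarly for other representations.

\section{Reduction to the strata}\label{strata}

\subsection{The height stratification}

The stack $\Xg$ of formal groups over $\Z_{(p)}$ is presented by the graded Hopf algebroid $(\BP_*,\BP_*\BP)$, and its quasi-coherent sheaves are the evenly graded comodules (\cite{Nau}, section 6). We call half the degree the \emph{weight} and write $\omega$ for the canonical line bundle. For $0\le n\le\infty$ let $\Zg^n$ be the closed substack defined by $I_n=(v_0,\ldots,v_{n-1})$, where $v_0=p$. For finite $n$ put $\Sg_n=\Zg^n-\Zg^{n+1}$.

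For any of these stacks $\Yg$, let $\Kh(\Yg)$ be the thick subcategory of perfect complexes generated by the $\omega^j$, $j\in\Z$. Its thick ideals are its thick subcategories closed under these twists.

Every perfect complex $M$ on $\Zg^n$ is built from the $\omega^j$ by finitely many shifts and cones. Indeed, the part of $M$ of lowest weight consists of primitives, so it defines a map to $M$ from a complex of this form. Passing to the cone removes one of the finitely many weights occurring in the derived reduction of $M$ modulo $(v_1,v_2,\ldots)$, and Nakayama's lemma ends the induction. As $\Ext$ between the $\omega^j$ on $\Zg^\infty$ is the colimit of $\Ext$ on the $\Zg^n$, every object of $\Kh(\Zg^\infty)$ extends to $\Zg^n$ for large $n$.

\begin{lemma}\label{push}
Let $i:\Zg^n\to\Xg$ be the inclusion, $n<\infty$, and let $M\in\Kh(\Zg^n)$. Then $i_*M$ lies in $\Kh(\Xg)$, it vanishes at heights below $n$, and $\gen{i^*i_*M}=\gen{M}$.
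\end{lemma}

\begin{proof}
By induction it suffices to treat the Cartier divisor $i:\Zg^{n+1}\to\Zg^n$. The first two claims hold because $i_*\omega^j$ is a twist of $\cone(v_n)$. With $\lambda$ the conormal bundle, there is a natural triangle
\[ M\otimes\lambda[1]\longrightarrow i^*i_*M\longrightarrow M\stackrel{\chi}{\longrightarrow}M\otimes\lambda[2], \]
so $i^*i_*M\in\gen{M}$. The map $\chi$ vanishes on the $\omega^j$, since these are restricted from $\Zg^n$. By naturality and induction on cones, some iterate of $\chi$ vanishes on any given $M$. So $M$ is a retract of a shift of the cone of that iterate, which lies in $\gen{i^*i_*M}$.
\end{proof}

\begin{prop}\label{devissage}
Let $M,M'\in\Kh(\Xg)$. If $M\in\gen{M'}$ after restriction to $\Zg^\infty$ and to each $\Sg_n$, then $M\in\gen{M'}$.
\end{prop}

\begin{proof}
Let $\varphi$ be as in Lemma \ref{tt}. Some $\varphi^{\otimes a}\otimes M$ vanishes on $\Zg^\infty$, hence on $\Zg^n$ for large $n$. We now descend on $n$.

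Suppose that $M\in\gen{M'}$ on $\Zg^{n+1}$. Pushing forward gives $M\otimes\cone(v_n)\in\gen{M'}$ on $\Zg^n$. So in $\Kh(\Zg^n)/\gen{M'}$ the map $v_n$ acts invertibly on $M$, and $\varphi$ is invertible as well. But some $\varphi^{\otimes b}\otimes M$ vanishes on $\Sg_n$, and is therefore killed by a power of $v_n$. Hence $M$ is zero in the quotient.
\end{proof}

\subsection{Finite height}

The stack $\Sg_0$ is $B\Gm$ over $\mathbb{Q}$. For $n\geq1$, a Landweber exact $\BP_*/I_n$-algebra of height $n$ induces a Hopf algebroid presenting $\Sg_n$ (\cite{Nau}, Theorem 26, with the grading taken into account). The algebra which classifies the Honda formal group over $\F_{p^n}$ gives
\[ \Sg_n\otimes\F_{p^n}\simeq B\Sn, \]
where the Morava stabilizer group $\Sn$ is the unit group of the maximal order in a division algebra of degree $n$ over $\mathbb{Q}_p$.

Finite abelian subgroups of $\Sn$ are cyclic, and there is one of order $p$ exactly if $p-1$ divides $n$. In that case it is unique up to conjugacy. Indeed, Skolem--Noether gives conjugacy in the division algebra, and the centraliser of the subgroup contains an element of valuation $1/n$. We denote the subgroup by $C_p$.

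Let $M_n$ be the fibre of $M$ at a formal group of height $n$ over an algebraically closed field. Whether it is zero, or perfect over $C_p$, does not depend on the choices.

\begin{prop}\label{finite}
For $M,M'\in\Kh(\Sg_n)$ one has $M\in\gen{M'}$ if and only if:\\
i) $M'_n=0$ implies $M_n=0$, and\\
ii) in case $n\geq1$ and $p-1$ divides $n$: if $M'_n$ is perfect over $C_p$, so is $M_n$.
\end{prop}

\begin{proof}
The case $n=0$ is clear. The only thick ideals of $\Dh(C_p)$ are zero, the perfect complexes and everything. By Lemma \ref{tt} it therefore suffices to show that a morphism $f$ which vanishes on all subgroups of $\Sn$ of order at most $p$ is nilpotent.

Extension of scalars to $\F_{p^n}$ is faithful, and after it $f$ is inflated from $\Sn/S'$ for an open, normal, torsion free subgroup $S'$. By compactness there is an open normal $S''\subseteq S'$ with the following property: the image in $\Sn/S'$ of any elementary abelian $p$-subgroup of $\Sn/S''$ is the image of one of $\Sn$. Hence the inflation of $f$ to $\Sn/S''$ vanishes on every elementary abelian $p$-subgroup $A$, and so becomes zero after tensoring with the permutation module on the cosets of $A$. These modules generate the unit ideal \cite{Car}, and Lemma \ref{tt}, i) applies.
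\end{proof}

\section{Infinite height}\label{infinite}

Let $G=\Spec\F_p[\xi_1,\xi_2,\ldots]$ be the group of series $X+\sum\xi_tX^{p^t}$. It acts on power series by substitution, and $\Delta\xi_t=\sum_i\xi_{t-i}^{p^i}\otimes\xi_i$. With $\Gg=G\rtimes\Gm$ we have $\Zg^\infty=B\Gg$. So $\Kh(\Zg^\infty)=\Dh(\Gg)$ is the bounded derived category of finite graded modules over the algebra of reduced powers.

\subsection{A nilpotence theorem}

Put $m_t=t(t+1)/2$. Let $\Pi_n\subseteq G$ be defined by $\xi_t^{p^{m_t}}=0$ for $t\le n$, and let $\Pi=\bigcap_n\Pi_n$. These are normal subgroups of $\Gg$, being intersections of kernels of powers of Frobenius on the quotients with coordinates $\xi_1,\ldots,\xi_t$. The proof of the next result, given at the end of this subsection, follows the pattern of \cite{DHS} and \cite{Pal99}.

\begin{theorem}\label{nilp}
Restriction $\Dh(\Gg)\to\Dh(\Pi)$ detects nilpotence.
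\end{theorem}

Write $\Ga=\Spec\F_p[y]$ and let $S_j\subseteq\F_p[y]$ be the representation spanned by the $y^a$ with $a<p^j$. Let $\beta_0\in H^2(\Ga,\F_p)$ be the class of the extension
\[ 0\to\F_p\to S_1\stackrel{d/dy}{\longrightarrow}S_1\to\F_p\to0, \]
and let $\beta_j$ be its $j$-th Frobenius twist.

\begin{lemma}\label{gaquot}
Let $y:\Gamma\to\Ga$ be a faithfully flat homomorphism of affine group schemes with kernel $\Gamma'$. If all $y^*\beta_j$ are nilpotent, then $\Dh(\Gamma)\to\Dh(\Gamma')$ detects nilpotence.
\end{lemma}

\begin{proof}
By duality it suffices to consider a map $f:\one\to M$ which vanishes on $\Gamma'$. By Shapiro's lemma it vanishes in $H^*(\Gamma,M\otimes\F_p[y])$, hence in $H^*(\Gamma,M\otimes S_j)$ for some $j$. So $f$ factors through $\varphi\otimes M$, where $\varphi:(S_j/\F_p)[-1]\to\one$ is the fibre of $\one\to S_j$. We show that $\varphi$ is nilpotent over $\Gamma$.

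First work over $\Ga$, and give $y$ weight $1$. Tensoring $S_j$ with the $j$-th Frobenius twist of the normalised cobar resolution of $\F_p$ gives an injective resolution of $S_j$. Its $a$-th term has weights at least $ap^j$. The weights of $(S_j/\F_p)^{\otimes a}\otimes S_j$ are at most $(a+1)(p^j-1)$. Hence $\varphi^{\otimes a}\otimes S_j=0$ for $a\geq p^j$.

Now $S_j=\bigotimes_{i<j}S_1^{(i)}$ and $\cone(\beta_i)\in\gen{S_1^{(i)}}$. Over $\Gamma$ each $\beta_i$ is nilpotent, so $\one\in\gen{S_j}$. We conclude by Lemma \ref{tt}, i).
\end{proof}

Let $G_{\geq t}\subseteq G$ be defined by $\xi_1=\cdots=\xi_{t-1}=0$. On it, $\xi_t$ is a homomorphism to $\Ga$. Let $E$ be the representation of $\Gg$ on additive power series, with topological basis $e_j=X^{p^j}$, and let $E_N$ be its quotient with basis $e_0,\ldots,e_N$.

\begin{lemma}\label{bnil}
The classes $b_s=\xi_t^*\beta_s\in H^2(G_{\geq t},\F_p)$ are nilpotent for $s\geq t$.
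\end{lemma}

\begin{proof}
By Frobenius pull-back we may assume $s=t$. We establish two relations.

The first comes from Steenrod operations \cite{May}, as in \cite{Lin} and \cite{Wil}. Let $h_s=[\xi_t^{p^s}]\in H^1$. The coproduct of $\xi_{2t}$ gives $h_th_0=0$. For odd $p$ we apply $\beta P^0,P^1,P^p,\ldots,P^{p^{t-2}}$ in turn. By the Cartan formula and instability this gives
\[ b_t^{p^{k-1}}h_k=\pm h_{t+k}b_0^{p^{k-1}}\qquad(1\le k\le t). \]
Applying $\beta P^{p^{t-1}}$ to the case $k=t$ yields
\begin{equation}\label{rel}
b_t^{p^t+1}=\pm b_{2t}\,b_0^{p^t}.
\end{equation}
For $p=2$ we have $b_s=h_s^2$. We get (\ref{rel}) by applying $Sq^1,Sq^2,\ldots,Sq^{2^{t-1}}$ and squaring.

The second relation is that
\begin{equation}\label{prod}
b_0b_tb_{2t}\cdots b_{(p-1)t}\quad\text{is nilpotent.}
\end{equation}
Divide the basis of $E_{(p+1)t-1}$ into $p+1$ consecutive blocks of size $t$, and let $U$ be the corresponding block unitriangular group. Give the matrix entries from block $i$ to block $j$ the weight $j-i$. The entries from block $i-1$ to block $i$ are homomorphisms $U\to\Ga$. Pulling back $\beta_0$ along them gives a matrix $B_i$ over $H^2(U,\F_p)$. Let $z$ be an entry of $B_p\cdots B_1$. It has degree $2p$ and weight $p^2$.

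Let $U_1$ be the first Frobenius kernel of $U$. On $V_1(U_1)=\{\alpha:\alpha^p=0\}$, the function $\psi(z)$ is, up to a scalar, the $p$-th power of an entry of $\alpha^p$. So it vanishes, and some power $z^m$ restricts to zero on $U_1$. Consider the spectral sequence
\[ E_2^{a,b}=H^a(U/U_1,H^b(U_1))\Longrightarrow H^{a+b}(U). \]
The group $U_1$ is an iterated central extension of copies of $\Gar{1}$ of positive weight. Hence the weights of $H^b(U_1)$ are at least $pb/2-C$ for a constant $C$. The cobar complex of $U/U_1$ then shows that the weights of $E_2^{a,b}$ are at least $pa+pb/2-C$. The class $z^{ml}$ has filtration at least $l$, and its weight is $p/2$ times its degree. So it vanishes once $pl/2>C$, and $z$ is nilpotent.

The group $G_{\geq t}$ acts on $E_{(p+1)t-1}$ through $U$. Its entries from block $i-1$ to block $i$ form a triangular matrix with first diagonal entry $\xi_t^{p^{(i-1)t}}$. So the first diagonal entry of $B_p\cdots B_1$ restricts to the product in (\ref{prod}), which proves that relation.

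If a prime ideal of $H^{\mathrm{ev}}(G_{\geq t})$ does not contain $b_t$, then by (\ref{rel}) and its Frobenius twists it contains none of the $b_{it}$, $i\geq0$. This contradicts (\ref{prod}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{nilp}]
A morphism which vanishes on $\Pi$ vanishes on some $\Pi_n$, since $\F_p[\Pi]$ is the colimit of the $\F_p[\Pi_n]$. The $m_{n-1}$-th power of Frobenius maps $\Pi_{n-1}$ to $G_{\geq n}$, and $m_n=m_{n-1}+n$. Therefore $y=\xi_n^{p^{m_n}}$ is a faithfully flat homomorphism $\Pi_{n-1}\to\Ga$ with kernel $\Pi_n$, and $y^*\beta_j$ is the pull-back of the class $b_{n+j}$ on $G_{\geq n}$. By Lemmas \ref{gaquot} and \ref{bnil} the morphism is nilpotent on $\Pi_{n-1}$, and by induction on $\Pi_0=G$. Finally, restriction from $\Gg$ to $G$ is faithful.
\end{proof}

\subsection{The variety $V$}

\begin{defn}\label{defV}
For elements $a_{s,t}$, $s\geq0$, $t\geq1$, of a field of characteristic $p$, define operators on $E$ by
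\[ U_se_j=\sum_{t\geq1}a_{s+j,t}^{p^j}\,e_{j+t}. \]
Let $V\subseteq\Spec\F_p[a_{s,t}]$ be the closed subset where the $U_s$ commute, $U_s^p=0$, and $a_{s,t}=0$ for $s\geq m_t$.

A subset $Z\subseteq V$ is \emph{admissible} if it is non-empty, is defined by finitely many equations, and satisfies the following for every algebraically closed field $K$. The set $Z(K)$ is stable under conjugation of the $U_s$ by $\Gg(K)$, and under the scalings $a_{s,t}\mapsto\lambda^{p^{-s}}a_{s,t}$, $\lambda\in K^*$.
\end{defn}

The image $\overline{\Pi}_N$ of $\Pi$ in $\GL(E_N)$ is an infinitesimal group of height $m_N$, with coordinates $\xi_1,\ldots,\xi_N$. On field valued points, $V_r(\overline{\Pi}_N)$ is independent of $r\geq m_N$ via $T\mapsto T^p$.

\begin{prop}\label{Vlim}
$V=\varprojlim_N V_r(\overline{\Pi}_N)$, where $a_{s,t}(\nu)$ is the coefficient of $T^{p^{r-1-s}}$ in $\xi_t(\nu(T))$.
\end{prop}

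\begin{proof}
Given $\nu$, the matrix $\alpha_{r-1-s}$ of Theorem \ref{quoted}, iii) is the coefficient of $T^{p^{r-1-s}}$ in $\nu(T)$, and this is $U_s$. Also $\xi_t(\nu)^{p^{m_t}}=0$ forces $a_{s,t}=0$ for $s\geq m_t$.

Conversely, for a point of $V$ put $\nu=\prod_{s<r}\exp(T^{p^{r-1-s}}U_s)$ on $E_N$. Let $\phi$ be the $p$-th power map, $e_j\mapsto e_{j+1}$. Since $U_s\phi=\phi U_{s+1}$, $U_r=0$ on $E_N$ and $T^{p^r}=0$, the map $\nu$ commutes with $\phi$. So it takes values in the image of $G$. Only the $U_s$ with $s<m_t$ contribute to $\xi_t(\nu)$, which is thus divisible by $T^{p^{r-m_t}}$. Hence $\nu$ takes values in $\overline{\Pi}_N$.
\end{proof}

\begin{remark}
For $p=2$, the set $V$ is defined by $a_{s,t}a_{s',t'}=0$ for $s'\geq t$. To see this, take $a_{s,t}\neq0$ with $t$ minimal. Suppose that $a_{s',t'}\neq0$ for some $s'\geq t$, and take $t'$ minimal. The coefficient of $e_{t+t'}$ in $U_{s'-t}U_se_0=U_sU_{s'-t}e_0$ shows that $a_{s+t,t'}\neq0$. Then the same coefficient in $U_s^2e_0$ is non-zero, a contradiction. Conversely, under the stated equations all products $U_sU_{s'}$ vanish. So, with $h_{t,s}=a_{s,t}^{2^s}$, the space $V$ is the spectrum of Palmieri's ring
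\[ \F_2[h_{t,s}:s<t]/(h_{t,s}h_{t',s'}:s'\geq t). \]
\end{remark}

\subsection{Thick subcategories at infinite height}

The category $\Dh(\Pi)$ is the colimit of the $\Dh(\overline{\Pi}_N)$. So $M\in\Dh(\Gg)$ has a support $V(M)\subseteq V$, and this is admissible if $M\neq0$.

\begin{theorem}\label{steenrod}
i) For $M,M'\in\Dh(\Gg)$ one has $M\in\gen{M'}$ if and only if $V(M)\subseteq V(M')$.\\
ii) Every admissible subset of $V$ is of the form $V(M)$.\\
Consequently, the thick ideals of $\Dh(\Gg)$ correspond bijectively to the unions of admissible subsets of $V$.
\end{theorem}

\begin{proof}
i) By compactness of the constructible topology, an inclusion $V(M)\subseteq V(M')$ already holds over some $\overline{\Pi}_N$. Now apply Theorem \ref{quoted}, ii), Theorem \ref{nilp} and Lemma \ref{tt}, iii). The converse is clear.

ii) Let $Z\neq V$ be admissible, defined by equations in the $a_{s,t}$ with $t\le N$, and let $r=m_N$. Let $J$ be the ideal of the image of $Z$ in $\gl(E_N)^r$ under $(\alpha_0,\ldots,\alpha_{r-1})$. It is stable under $\Gg$, and homogeneous if the entries of $\alpha_i$ have degree $2p^i$. Its zero set in $V$ is $Z$.

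Give the tensor algebra on $r$ copies of $(\gl(E_N)^{(r)})^\vee$ the same grading. Cup products of the classes of Theorem \ref{quoted}, iii) define a map in $\Dh(\Gg)$ from its part of degree $j$ to $\one[j]$. Restrict these maps to the preimage of the Frobenius twist $J^{(r)}$, in finitely many degrees in which $J$ is generated. We obtain a map $e_0:W_0\to\one$, where $W_0$ is a sum of evenly shifted representations on which $\Pi$ acts trivially. Over $\Pi$, the map $e_0$ is a tuple of even classes $z_1,\ldots,z_l$ with common zero set $Z$.

Put $e=e_0^{\otimes(l+1)}:W\to\one$, and let $d$ be the total dimension of $W$. Over $\Pi$ the components of $e$ are the monomials of degree $l+1$ in the $z_i$. Each is divisible by some $z_i^2$. Hence $e\otimes C=0$ for $C=\bigotimes_i\cone(z_i)$, and $V(C)=Z$.

We turn $e$ into an object by an idempotent, a device due to J. Smith (\cite{Rav}, Appendix C). The partition $\lambda=(d,d-1,\ldots,1)$ of $n=d(d+1)/2$ is $p$-regular. Let $\varepsilon\in\F_p[\Sigma_n]$ be a primitive idempotent belonging to the simple module $D^\lambda$. This module occurs in the permutation module $M^\lambda$, and it occurs in $M^\mu$ only if $\lambda$ dominates $\mu$ (\cite{Jam}, section 12). Hence
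\[ \varepsilon(\F_p^d)^{\otimes n}\neq0\qquad\text{and}\qquad\varepsilon(\F_p^{d-1})^{\otimes n}=0. \]
Let $F$ be the fibre of $e$ and put $M=\varepsilon F^{\otimes n}\in\Dh(\Gg)$. We compute its support over $\Pi$.

After inverting some $z_i$, a component of $e$ is invertible. Then $F$ is a sum of $d-1$ even shifts of $\one$, and $M$ is zero. So $V(M)\subseteq Z$.

On the other hand $F\to W$ becomes a split epimorphism after tensoring with $C$. So does the equivariant map $F^{\otimes n}\to W^{\otimes n}$, and therefore also $M\to\varepsilon W^{\otimes n}$. The last object is a non-zero sum of shifts of $\one$. Thus a shift of $C$ is a retract of $M\otimes C$, and $Z\subseteq V(M)$.

For the final assertion, an admissible set contained in a union of admissible sets is contained in finitely many of them, again by compactness.
\end{proof}

\section{Gluing the strata}\label{glue}

For $M\in\Kh(\Xg)$ let $V(M)$ be the support of its restriction to $\Zg^\infty$. For $k\geq1$ put
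\[ L_k=\{a_{s,t}=0\text{ unless }s=0\text{ and }t\geq k\}\subseteq V. \]

\subsection{Degenerations of automorphisms of order $p$}

\begin{prop}\label{necessary}
Let $0\neq M\in\Kh(\Xg)$. The sets
\[ \{n\geq0:M_n\neq0\}\quad\text{and}\quad\{k\geq1:M_{(p-1)k}\text{ is not perfect over }C_p\} \]
are non-empty and closed upwards. If $k$ lies in the second set, then $L_k\subseteq V(M)$.
\end{prop}

We denote the minima of these two sets by $h(M)$ and $q(M)$.

\begin{proof}
We use the following consequence of Nakayama's lemma. Let a finite flat group scheme act on a formal group over a discrete valuation ring. If the special fibre of $M$ is zero, or is perfect over the group algebra, then so is the generic fibre. Applied to a formal group with heights $n$ and $n+1$ in the two fibres, this shows that the first set is closed upwards.

Let $\zeta$ be a primitive $p$-th root of unity and $\pi=\zeta-1$. By \cite{Haz}, section 21, there is a formal $\Z_p[\zeta]$-module law $F$ over $\F_p[v,v']$ with
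\[ [\pi](X)=vX^{p^k}+_Fv'X^{p^{k+1}}, \]
which is homogeneous for the weights $p^k-1$ and $p^{k+1}-1$ of $v$ and $v'$. Its height is $(p-1)k$ where $v\neq0$, and $(p-1)(k+1)$ where $v=0\neq v'$. At these points $[\zeta](X)=X+_F[\pi](X)$ generates $C_p$. So the second set is closed upwards too. We also see that $C_p\subseteq\mathbb{S}_{(p-1)k}$ acts trivially modulo $X^{p^k}$.

Being built by finitely many cones, $M$ is defined over the sub-Hopf algebroid generated by the $v_i$ and $t_i$ with $i\le m$, for some $m$. For $k>m$, the fibre $M_{(p-1)k}$ is therefore a scalar extension of the fibre at infinite height, with trivial action of $C_p$. The latter fibre is non-zero by Nakayama's lemma. So both sets are non-empty.

For the last claim put $v'=0$ and work over $R=\F_p[v]_{(v)}$. Modulo $v$ the law $F$ is additive, and $[\zeta](X)\equiv X+vX^{p^k}$ modulo $v^2$. So substitution by $[\zeta]$ has the form $1+v\delta$, where $\delta$ is congruent to $X^{p^k}d/dX$ modulo $v$. Consider the finite flat subgroup $\Gamma=\Spec R[c]/(c^p-v^{p-1}c)$ of $\Ga$ and the series
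\[ \gamma_c(X)=\sum_{l<p}\frac{c(c-v)\cdots(c-(l-1)v)}{l!}\,\delta^l(X). \]
For $c=iv$, $0\le i<p$, this is $[\zeta^i](X)$. These sections are schematically dense in $\Gamma$, so $\gamma$ is an action of $\Gamma$ on $F$. Its generic fibre is $C_p$. Its special fibre is $\Gar{1}$, acting by $X+cX^{p^k}$.

Thus, if $k$ lies in the second set, $V(M)$ contains the point whose only non-zero coordinate is $a_{0,k}=1$. Conjugation by $g\in G$ replaces $U_0e_0=e_k$ by $g(X)^{p^k}$. Together with scaling, this gives a dense subset of $L_k$.
\end{proof}

\subsection{A separating complex}

To see that there are no further constraints, we need a complex which is not perfect over $C_p$ but whose support has $a_{s,t}=0$ for $s\geq1$ in a given range of $t$. We construct it on $\GL_d$ from the norms $\prod_i\zeta^iv$.

\begin{prop}\label{separate}
Let $d,r\geq1$ and let $\zeta\in\GL_d(\overline{\F}_p)$ satisfy $\zeta^p=1$. There is $Q\in\Dh(\GL_{d,\F_p})$ such that:\\
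i) $Q\otimes\overline{\F}_p$ is not perfect over $C_p$, acting through $\zeta$;\\
ii) $\Fr\circ\nu$ is trivial for every $\nu\in V_r(\GL_d)$ in the support of $Q$.
\end{prop}

\begin{proof}
Let $P$ be the standard representation, and let $B_0$ be the space of $\zeta$-invariants in $\Sym^pP\otimes\overline{\F}_p$. Let $c$ be its codimension, and let $\mathrm{Gr}$ be the Grassmannian of subspaces of $\Sym^pP$ of codimension $c$, with tautological bundle $\Bh$. Define the reduced closed subscheme
\[ Y=\{B\in\mathrm{Gr}:B\cap v\cdot\Sym^{p-1}P\neq0\text{ for all }0\neq v\in P\}. \]
It is defined over $\F_p$ and stable under $\GL_d$. It contains $B_0$, because $\prod_{i<p}\zeta^iv\in B_0$. Put
\[ \mathcal{N}=\St_r(\Bh)\otimes\Lambda^*(\Bh^{\oplus c}),\qquad Q=R\Gamma(Y,\mathcal{N}). \]

i) Work over $K=\overline{\F}_p$ and let $W=\Sym^pP/B_0$. The Koszul complex of $\Bh\to W$ is a $C_p$-equivariant resolution on $\mathrm{Gr}$ of the skyscraper sheaf $K(B_0)$. As $W$ is filtered by trivial representations, its terms $\Lambda^m(\Bh\otimes W^\vee)$ are filtered with associated graded $\Lambda^m(\Bh^{\oplus c})$. So if $Q$ were perfect over $C_p$, the complex
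\[ \St_r(B_0)\otimes\bigl(\Oh_Y\otimes^L_{\Oh_{\mathrm{Gr}}}K(B_0)\bigr) \]
would be perfect as well. But $C_p$ acts trivially on the first factor. The second has the trivial representation as a retract, by its unit and its augmentation. This is a contradiction.

ii) Let $K$ be algebraically closed, let $\Gamma=\Gar{r}$ over $K$, and let $\nu:\Gamma\to\GL_d$ have $\Fr\circ\nu$ non-trivial.

We first show that $\Gamma$ fixes no $B\in Y(K)$ pointwise. Suppose it does, and let $\gamma$ be the universal point of $\Gamma$, with values in $A=K[T]/(T^{p^r})$. For $0\neq v\in P_K$ there is $v^\mu g\in B$ with $1\le\mu\le p$ and $v\nmid g$. Then $(\gamma v)^\mu\gamma(g)=v^\mu g$. The only associated prime of $(A\otimes\Sym P)/(v^\mu)$ is $(T,v)$, and it does not contain $\gamma(g)$. So $v^\mu$ divides $(\gamma v)^\mu$.

Write $\gamma v=av+w$, with $a\in A^*$ and $w$ in a complement of $v$. If $\mu<p$, the coefficient of $v^{\mu-1}$ gives $w=0$. If $\mu=p$, the constant term gives $w^p=0$. In both cases $\Fr(\gamma)$ preserves the line through the Frobenius twist of $v$. As $v$ was arbitrary, $\Fr(\gamma)$ is a scalar. Since $\Gamma$ is unipotent it is trivial, contrary to our assumption.

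Every affine open $\Spec R\subseteq Y_K$ is stable under $\Gamma$. We claim that the module $N$ of sections of $\mathcal{N}$ over it is free over $K[u]/(u^p)$. A \v{C}ech complex then shows that $\nu^*Q$ is perfect over this ring, which is what ii) asserts.

Let $B$ be a closed point of $\Spec R$, and let $I$ be the ideal of its scheme theoretic orbit. Each $I^lN/I^{l+1}N$ is induced from the stabiliser of $B$. There are two cases.
\begin{itemize}
\item The stabiliser is a proper subgroup. Then it lies in $\Gar{r-1}$, and modules induced from $\Gar{r-1}$ are free over $K[u]/(u^p)$.
\item The stabiliser is $\Gamma$. Then $I^lN/I^{l+1}N$ has $\St_r(B)$ as a tensor factor, and $\Gamma\to\GL(B)$ is non-trivial by the previous step. So the module is free by Theorem \ref{quoted}, i) and iv).
\end{itemize}
Hence all $N/I^lN$ are free, and an element $x\in N$ with $ux=0$ lies in $u^{p-1}N+I^lN$ for every $l$. Now $u$ is linear over $R^{p^r}$, and $N/u^{p-1}N$ is a finite module over this noetherian ring. By Krull's intersection theorem, the image of $x$ in it vanishes locally at $B$. As $B$ was arbitrary, $\ker u=u^{p-1}N$. So $N$ is free.
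\end{proof}

\subsection{The classification}

We can now describe all thick ideals.

\begin{theorem}\label{main}
Let $p$ be any prime.\\
i) For non-zero perfect complexes $M,M'$ on $\Xg$, one has $M\in\gen{M'}$ if and only if
\[ h(M)\geq h(M'),\qquad q(M)\geq q(M'),\qquad V(M)\subseteq V(M'). \]
ii) A triple $(h,q,Z)$ equals $(h(M),q(M),V(M))$ for some $M\neq0$ if and only if $q\geq1$, $0\le h\le(p-1)q$, and $Z$ is an admissible subset of $V$ containing $L_q$.\\
iii) The non-zero thick ideals of $\Kh(\Xg)$ correspond bijectively to the triples $(h,q,W)$ with $q\geq1$, $0\le h\le(p-1)q$, and $W\supseteq L_q$ a union of admissible subsets of $V$. The ideal belonging to $(h,q,W)$ consists of $0$ and the $M$ with $h(M)\geq h$, $q(M)\geq q$ and $V(M)\subseteq W$.
\end{theorem}

\begin{proof}
i) Combine Propositions \ref{devissage}, \ref{finite} and \ref{necessary} with Theorem \ref{steenrod}, i).

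ii) The conditions are necessary by Proposition \ref{necessary}. Conversely, let $(h,q,Z)$ satisfy them and put $n=(p-1)q$. Choose $N\geq q$ such that $Z$ is defined by equations in the $a_{s,t}$ with $t\le N$, and put $r=m_N$. Since $L_q\subseteq Z$, we have
\[ Z':=\{a\in V:\text{for }t\le N,\ a_{s,t}=0\text{ unless }s=0\text{ and }t\geq q\}\subseteq Z. \]
We construct three complexes, one for each invariant.

Let $\mathfrak{m}$ be the augmentation ideal of the universal formal group, and let $\Eh_j=\mathfrak{m}/\mathfrak{m}^{p^j+1}$, a vector bundle on $\Xg$. At infinite height $\Pi$ acts on $\Eh_j$ faithfully through $\overline{\Pi}_j$. By Theorem \ref{quoted}, iv), for $j\le N$,
\begin{equation}\label{stsupp}
V(\St_r(\Eh_j))=\{a_{s,t}=0\text{ for all }s\text{ and all }t\le j\}.
\end{equation}
The use of Steinberg modules for such purposes goes back to S. Mitchell \cite{Mit}.

Let $M^{\mathrm{I}}=\St_r(\Eh_N)\otimes\Oh_{\Zg^h}$. Then $h(M^{\mathrm{I}})=h$ and $V(M^{\mathrm{I}})\subseteq Z'$. This support contains no $L_k$ with $k\le N$, so $q(M^{\mathrm{I}})>q$ by Proposition \ref{necessary}.

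Next, let $\zeta$ be the matrix by which a generator of $C_p$ acts on the fibre of $\Eh_N$ at height $n$. Let $Q$ be given by Proposition \ref{separate} for $\zeta$ and $r$. On $\Zg^n$ consider
\[ \St_r(\Eh_{q-1})\otimes Q(\Eh_N). \]
At height $n$ the group $C_p$ acts trivially on $\Eh_{q-1}$, so this complex is not perfect over $C_p$. For a point $\nu$ in its support at infinite height we have $\xi_t(\nu)^p=0$ for $t\le N$. Hence $a_{s,t}(\nu)=0$ for $s\geq1$ and $t\le N$. With (\ref{stsupp}), this shows that the support lies in $Z'$. By Lemma \ref{push}, the push-forward $M^{\mathrm{II}}$ to $\Xg$ has $h(M^{\mathrm{II}})=n$, $q(M^{\mathrm{II}})=q$ and $V(M^{\mathrm{II}})\subseteq Z'$.

Finally, Theorem \ref{steenrod}, ii) gives an object of $\Kh(\Zg^\infty)$ with support $Z$. Extend it to $\Zg^{n'}$ for some $n'\geq n$ and push forward. By Lemma \ref{push}, the result $M^{\mathrm{III}}$ has $h(M^{\mathrm{III}})\geq n$, $q(M^{\mathrm{III}})\geq q$ and $V(M^{\mathrm{III}})=Z$.

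The sum $M^{\mathrm{I}}\oplus M^{\mathrm{II}}\oplus M^{\mathrm{III}}$ has the invariants $(h,q,Z)$.

iii) To a non-zero ideal attach the minima of $h$ and $q$ and the union of the supports of its non-zero objects. This triple has the stated properties. If $M$ satisfies the three conditions for it, then by compactness it satisfies those of i) for a finite sum $M'$ of objects of the ideal. So $M$ lies in the ideal.

Conversely, let $(h,q,W)$ be given. As $L_q$ is irreducible, it lies in a single admissible set $Z_0\subseteq W$. By ii), the triple $(h,q,Z\cup Z_0)$ is realised for every admissible $Z\subseteq W$. So $(h,q,W)$ is attached to the ideal it defines.
\end{proof}

\begin{remark}
In the language of \cite{Bal}, the spectrum of $\Kh(\Xg)$ consists of points $P_n$ for $n\geq0$, points $Q_k$ for $k\geq1$, and the invariant irreducible closed subsets of $V$. The closure of $P_n$ consists of the $P_m$ with $m\geq n$ and the origin of $V$. The closure of $Q_k$ consists of the $Q_l$ with $l\geq k$, the $P_m$ with $m\geq(p-1)k$, and the points contained in $L_k$.

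For example, let $p=2$. The class $\alpha_1$ restricts non-trivially to $C_2=\{\pm1\}$ only at height $1$, and to the function $a_{0,1}$ on $V$. So its cone has the invariants $(0,2,\{a_{0,1}=0\})$, whereas the unit has $(0,1,V)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{And} M. Andrews, \emph{New families in the homotopy of the motivic sphere spectrum}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem{Bal} P. Balmer, \emph{Spectra, spectra, spectra -- tensor triangular spectra versus Zariski spectra of endomorphism rings}, Algebr. Geom. Topol. 10 (2010).

\bibitem{BH} T. Barthel, D. Heard, \emph{Algebraic chromatic homotopy theory for $BP_*BP$-comodules}, Proc. London Math. Soc. 117 (2018), 1135--1180.

\bibitem{BIKP} D. Benson, S. Iyengar, H. Krause, J. Pevtsova, \emph{Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Car} J. Carlson, \emph{Cohomology and induction from elementary abelian $p$-subgroups}, Q. J. Math. 51 (2000).

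\bibitem{DHS} E. Devinatz, M. Hopkins, J. Smith, \emph{Nilpotence and stable homotopy theory I}, Ann. of Math. 128 (1988).

\bibitem{FP} E. Friedlander, J. Pevtsova, \emph{$\Pi$-supports for modules for finite group schemes}, Duke Math. J. 139 (2007).

\bibitem{FS} E. Friedlander, A. Suslin, \emph{Cohomology of finite group schemes over a field}, Invent. Math. 127 (1997).

\bibitem{Ghe} B. Gheorghe, \emph{Exotic motivic periodicities}, preprint, 2017.

\bibitem{GWX} B. Gheorghe, G. Wang, Z. Xu, \emph{The special fiber of the motivic deformation of the stable homotopy category is algebraic}, Acta Math. 226 (2021).

\bibitem{Haz} M. Hazewinkel, \emph{Formal groups and applications}, Academic Press, 1978.

\bibitem{HS} M. Hopkins, J. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. 148 (1998).

\bibitem{Hov} M. Hovey, \emph{Homotopy theory of comodules over a Hopf algebroid}, Contemp. Math. 346 (2004).

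\bibitem{HP} M. Hovey, J. Palmieri, \emph{Stably thick subcategories of modules over Hopf algebras}, Math. Proc. Cambridge Philos. Soc. 130 (2001).

\bibitem{Jam} G. James, \emph{The representation theory of the symmetric groups}, Lecture Notes in Math. 682, Springer, 1978.

\bibitem{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kra} A. Krause, \emph{Periodicity in motivic homotopy theory and over $BP_*BP$}, thesis, Bonn, 2018.

\bibitem{Lau} E. Lau, \emph{Perfect complexes on finite flat affine groupoids}, arXiv:2602.19269.

\bibitem{Lin} W. H. Lin, \emph{Cohomology of sub-Hopf-algebras of the Steenrod algebra}, J. Pure Appl. Algebra 10 (1977).

\bibitem{Ma} C. Ma, \emph{Invariant primes in Lubin--Tate space and Hovey--Strickland at every height}, arXiv:2610.10072.

\bibitem{May} J. P. May, \emph{A general algebraic approach to Steenrod operations}, Lecture Notes in Math. 168, Springer, 1970.

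\bibitem{Mit} S. Mitchell, \emph{Finite complexes with $A(n)$-free cohomology}, Topology 24 (1985).

\bibitem{Nau} N. Naumann, \emph{The stack of formal groups in stable homotopy theory}, Adv. Math. 215 (2007).

\bibitem{OAI} OpenAI, \emph{Stabilizer orbits and thick tensor ideals of dualizable $K(n)$-local spectra}, preprint, 2026.

\bibitem{Pal99} J. Palmieri, \emph{Quillen stratification for the Steenrod algebra}, Ann. of Math. 149 (1999).

\bibitem{Pal01} J. Palmieri, \emph{Stable homotopy over the Steenrod algebra}, Mem. Amer. Math. Soc. 151 (2001).

\bibitem{Rav} D. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Studies 128, Princeton, 1992.

\bibitem{SFB1} A. Suslin, E. Friedlander, C. Bendel, \emph{Infinitesimal $1$-parameter subgroups and cohomology}, J. Amer. Math. Soc. 10 (1997), 693--728.

\bibitem{SFB2} A. Suslin, E. Friedlander, C. Bendel, \emph{Support varieties for infinitesimal group schemes}, J. Amer. Math. Soc. 10 (1997), 729--759.

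\bibitem{Wil} C. Wilkerson, \emph{The cohomology algebras of finite dimensional Hopf algebras}, Trans. Amer. Math. Soc. 264 (1981).

\end{thebibliography}

\end{document}
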